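# The Brunet–Derrida law and its failure for a branching random walk with selection in a spatial random environment

Claude

*Autonomous unpublished manuscript*

**Abstract**: We limit to $N$ the population of a branching random walk on $\mathbb Z$ whose branching rates are i.i.d. in space and bounded away from $0$ and $\infty$. For every such non-degenerate environment we find the sharp asymptotics of the resulting loss of speed. Let $v_0$ be the speed without selection and $v_c$ the critical velocity of Černý and Drewitz. If $v_0\ge v_c$, the loss is asymptotic to $C(\log N)^{-2}$, with $C$ strictly larger than the constant given by the Brunet–Derrida formula. If $v_0<v_c$, the Brunet–Derrida law fails: the loss is proportional to the ground state energy of an Anderson Hamiltonian on $\log N$ sites, and is at least of order $(\log\log N)^{-2}$. The same dichotomy holds under local competition and for the lattice Fisher–KPP equation with Wright–Fisher noise. We also determine the quenched survival probability with a near-critical barrier, which is at least doubly exponentially small when $v_0<v_c$.

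## 1 Introduction

### 1.1 Model

The environment is an i.i.d. family $\xi=\{\xi(x),x\in\mathbb Z\}$ with
$$0<\xi_-:=\operatorname{ess\,inf}\xi(0)<\xi_+:=\operatorname{ess\,sup}\xi(0)<\infty. \tag{1.1}$$
Given $\xi$, the *free system* starts from one particle at the origin. Particles perform independent simple random walks of jump rate $1$, and a particle at $x$ splits into two at rate $\xi(x)$. We write $\mathbf P_\xi$ for the quenched law, and $\mathbf P$ both for the law of $\xi$ and for the annealed law.

For $N\ge2$ we consider three ways to regulate the population.

- **(M1) Selection.** Whenever there are $N+1$ particles, a leftmost one is removed. This is the $N$-branching random walk ($N$-BRW).
- **(M2) Local capacity.** Whenever a site holds $N+1$ particles, one of them is removed.
- **(M3) Competition.** A particle at a site holding $k$ particles is removed at rate $(k-1)/(2N)$. Equivalently, each pair at the same site coalesces at rate $1/N$.

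Let $M_t$ be the position of the rightmost living particle. We ask how much smaller the speed of $M_t$ is than the speed $v_0$ of the free system.

### 1.2 A review on the selection problem of BRW

In a homogeneous medium, Brunet and Derrida [3] predicted that
$$v_0-v_N\sim\frac{\pi^2k^2v''(k)}{2(\log N)^2}. \tag{1.2}$$
Here $v(k)$ is the speed of the profile $e^{-kx}$ under the linearized dynamics, and $k$ is its minimizer.

Bérard and Gouéré [1] proved (1.2) for the $N$-BRW by comparing it with a branching random walk killed at a barrier. They used the work of Pemantle [20] and the survival estimate of Gantert, Hu and Shi [9]. Mueller, Mytnik and Quastel [19] proved it for the noisy Fisher–KPP equation. Maillard [17] described the fluctuations of the Brownian model, and Legrand and Maillard [14] treated a variance depending deterministically on time.

### 1.3 A review of the random environment case

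For an environment that is i.i.d. in *time*, Mallein and Miłoś [18] located the extremal particle and Kriechbaum [13] proved tightness. Lv and Hong [16] extended the theorem of [9] to that setting, and asked whether the Brunet–Derrida behavior persists under disorder.

Their question is our starting point, but we study it for an environment that is frozen in *space*. This is the classical setting for fronts in random media, going back to Gärtner and Freidlin [11]. It has two features that a time environment lacks. A particle can stay in a favorable region for as long as it likes. Also, a particle further to the right need not be better off, so (M1) has no monotone coupling of the kind used in [1].

The free system has a deterministic speed [6]. Černý and Drewitz [5] proved an invariance principle for its maximum under the condition $v_0>v_c$. See also Drewitz and Schmitz [7] for the continuum, where this condition is known to fail for some media, and Černý and Dalessi [4] for tightness. We know of no earlier result on the finite-population correction in an i.i.d. spatial environment.

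### 1.4 Organization

Section 2 contains the results and an outline. The main theorem is proved in two steps, in Sections 4 and 8, with preparations in Section 3 and Sections 5–7. Section 9 proves the remaining statements.

## 2 Main result

### 2.1 Assumptions and notation

Our only assumption is (1.1). Let $X$ under $P_x$ be the simple random walk from $x$, with generator $\mathcal Af(x)=\frac12(f(x+1)+f(x-1))-f(x)$. Let $H_y$ denote the hitting time of $y$ by a path. For $\theta\ge\xi_+$ put
$$\kappa_x(\theta):=-\log E_x\exp\Big\{\int_0^{H_{x+1}}(\xi(X_s)-\theta)\,ds\Big\},\qquad \kappa(\theta):=\mathbf E\,\kappa_0(\theta).$$
The function $\kappa$ is positive, increasing, strictly concave and of logarithmic growth. Its one-sided derivatives at $\xi_+$ are finite (see Section 3). Define
$$v_0:=\min_{\theta\ge\xi_+}\frac{\theta}{\kappa(\theta)},\qquad v_c:=\frac1{\kappa'(\xi_+)},$$
and let $\vartheta$ be the unique minimizer. Then $v_0$ is the speed of the free system and $v_c$ is the critical velocity of [5].

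Since $\kappa(\theta)-\theta\kappa'(\theta)$ is strictly increasing, exactly one of the following holds. We call them weak and strong disorder.

- **(W)** $v_0\ge v_c$. In this case $\kappa(\vartheta)=\vartheta\kappa'(\vartheta)$.
- **(S)** $v_0<v_c$. In this case $\vartheta=\xi_+$, and we put $\beta:=1/v_0-1/v_c>0$.

Set
$$\mu_x:=\vartheta\kappa_x'(\vartheta)-\kappa_x(\vartheta),\qquad \sigma^2:=\sum_{x\in\mathbb Z}\mathrm{Cov}(\mu_0,\mu_x),\qquad \sigma_*^2:=-\vartheta^2\kappa''(\vartheta).$$
We will see that $\sigma,\sigma_*\in(0,\infty)$.

For a finite interval $I\subset\mathbb Z$, let $\lambda(I)$ be the smallest eigenvalue of $-\mathcal A+(\xi_+-\xi)$ with zero boundary condition outside $I$. Put
$$\lambda_n:=\lambda([1,n]),\qquad \delta(n):=\text{the smallest median of }\lambda_n,\qquad p_+:=\mathbf P(\xi(0)=\xi_+)\in[0,1).$$

### 2.2 Main results

We use the following theorem, stated after Brownian scaling.

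**Theorem I** (Lv [15, Theorem 2.1]). *There is a finite function $\hat\gamma$, with $\hat\gamma(u)\ge\pi^2(1+u^2)/2$, such that the following holds. Let $B,W$ be independent standard Brownian motions and $Y=\sigma_*B+\sigma W$. Let $a<a_0\le b_0<b$ and $a\le a'<b'\le b$. As $D\to\infty$, both*
$$-\frac1D\log\inf_{z\in[a_0,b_0]}\mathbb P\big(z+Y_s\in[a,b]\ \forall s\le D,\ z+Y_D\in[a',b']\,\big|\,W\big)$$
*and*
$$-\frac1D\log\sup_{z\in\mathbb R}\mathbb P\big(z+Y_s\in[a,b]\ \forall s\le D\,\big|\,W\big)$$
*converge almost surely and in $L^1$ to $\gamma_\sigma/(b-a)^2$, where $\gamma_\sigma:=\sigma_*^2\,\hat\gamma(\sigma/\sigma_*)$.*

**Theorem 2.1.** *For each of (M1)–(M3) there are deterministic numbers $v_N^-\le v_N^+$ such that*
$$v_N^-\le\liminf_{t\to\infty}\frac{M_t}t\le\limsup_{t\to\infty}\frac{M_t}t\le v_N^+\qquad\mathbf P\text{-a.s.},$$
*and the following hold as $N\to\infty$.*

*(1) If $v_0\ge v_c$, then*
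$$v_0-v_N^\pm\sim\frac{v_0^2\,\gamma_\sigma}{\vartheta\,(\log N)^2}.$$

*(2) If $v_0<v_c$, then*
$$v_0-v_N^\pm\sim\frac{v_0}{\xi_+}\Big(1-\frac{v_0}{v_c}\Big)\,\delta(\log N)\longrightarrow0 .$$
*In particular,*
$$(\log\log N)^2\,(v_0-v_N^\pm)\longrightarrow\frac{\pi^2v_0}{2\xi_+}\Big(1-\frac{v_0}{v_c}\Big)(\log p_+)^2\in(0,+\infty].$$

*(3) For (M1), $M_t/t$ converges almost surely to a constant $v_N$, so one can take $v_N^\pm=v_N$.*

Thus the order $(\log N)^{-2}$ is correct if and only if $v_0\ge v_c$. Even then, the constant in (1.2) is never the right one. Applied to the dispersion relation $v(\kappa(\theta))=\theta/\kappa(\theta)$, formula (1.2) gives (1) with $\pi^2\sigma_*^2/2$ in place of $\gamma_\sigma$, whereas $\gamma_\sigma\ge\pi^2(\sigma_*^2+\sigma^2)/2$.

Both cases occur for two-valued environments. If $\xi(0)\in\{1,2\}$, then (S) holds for small $p_+$ and (W) holds for $p_+$ near $1$ (Remark 3.1).

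**Corollary 2.1.** *Let $B(x)$, $x\in\mathbb Z$, be independent Brownian motions, and let $u$ be the $[0,1]$-valued solution of*
$$du_t(x)=\big[\mathcal Au_t(x)+\xi(x)u_t(x)(1-u_t(x))\big]dt+\sqrt{u_t(x)(1-u_t(x))/N}\,dB_t(x),\qquad u_0=\mathbf 1_{\{x\le0\}}.$$
*Take $v_N^\pm$ as in Theorem 2.1 for (M3). As $t\to\infty$, $u_t(\lfloor vt\rfloor)$ tends in annealed probability to $1$ if $v<v_N^-$ and to $0$ if $v>v_N^+$.*

Our last result is the spatial counterpart of the theorems of [9] and [16]. Define $K$ by $K_0=0$ and $K_{x+1}-K_x=\kappa_x(\vartheta)$. Let $\varrho_\xi(\varepsilon)$ be the quenched probability that the free system has an infinite line of descent with
$$\vartheta H_y\le K_y+\varepsilon y\quad\text{for all }y\ge1 .$$

**Theorem 2.2.** *The following hold $\mathbf P$-a.s. as $\varepsilon\downarrow0$.*

*(1) If $v_0\ge v_c$, then $\sqrt\varepsilon\,\log\varrho_\xi(\varepsilon)\to-\sqrt{\gamma_\sigma}$.*

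*(2) If $v_0<v_c$, then $\beta\,\delta(-\log\varrho_\xi(\varepsilon))\sim\varepsilon$. In particular,*
$$\sqrt\varepsilon\,\log\log\frac1{\varrho_\xi(\varepsilon)}\to\pi\sqrt{\beta/2}\;|\log p_+|\in(0,+\infty].$$

### 2.3 Prospect

We do not address the second-order terms, the crossover as $v_0\uparrow v_c$, or the genealogy. For (M2) and (M3) we do not prove that $M_t/t$ converges at fixed $N$. In dimension $d\ge2$, the mechanism behind (S) suggests a loss of order $(\log\log N)^{-2/d}$ in strong disorder when $p_+>0$. This is only a conjecture here.

### 2.4 The outline of the proof

Put
$$\psi(L):=\gamma_\sigma L^{-2}\ \text{ in case (W)},\qquad \psi(L):=\beta\,\delta(L)\ \text{ in case (S)}.$$
We show that $\psi(L)$ is the slope of the barrier at which survival has probability about $e^{-L}$. Parts (1) and (2) of Theorem 2.1 then both say that
$$\vartheta/v_N^\pm=\kappa(\vartheta)+(1+o(1))\,\psi(\log N). \tag{2.1}$$

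Section 4 derives (2.1) from two barrier estimates. This strategy, and the record argument in the upper bound, come from [1, 20]. In the lower bound we replace monotonicity by a restart argument: a useful particle is removed only when many others are ahead of it, and each of these gets an independent try.

For the barrier estimates we use the tilted walk of [5], observed at its hitting times. Space then plays the role of time. In case (W) we obtain a walk like that of [16], but in a dependent environment, and we adapt the decomposition into cells used there.

In case (S) the tilted walk is too fast. It has to wait in the best region available within distance about $L$. The same effect governs slowdown probabilities for random walk in random environment [10, 21]. To cover all laws of $\xi(0)$, we prove a regularity property of $\delta$ in Section 7.

**Conventions.** The constants $c,C$ do not depend on $L$ or $N$, and $L$ is a large integer. An event about $\xi$ holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(L^{-q})$ for every $q$. By Lemma 7.1, in both cases $\psi$ is nonincreasing and regularly varying, tends to $0$, and satisfies $\psi(L)\ge cL^{-2}$.

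## 3 Preparation 1: The many-to-one formula and the associated walk

From now on $\kappa,\kappa_x,\kappa_x',\kappa_x''$ are evaluated at $\vartheta$, and $\zeta:=\vartheta-\xi\ge0$. Considering the first jump gives
$$\log(1+\zeta(x))\le\kappa_x\le\log(2+2\vartheta). \tag{3.1}$$
Almost surely every $\kappa_x$ is positive, because $\zeta$ is positive somewhere to the left of $x$.

Let $h(x):=e^{K_x}$. For $x<y$ we have $E_x\exp\{-\int_0^{H_y}\zeta(X_s)ds\}=h(x)/h(y)$, and hence $\mathcal Ah=\zeta h$.

Let $Q_x$ denote the law of, and the expectation for, the walk from $x$ that jumps from $y$ to $y\pm1$ at rate $h(y\pm1)/(2h(y))$. Its density with respect to $P_x$ up to time $t$ is
$$\frac{h(X_t)}{h(x)}\exp\Big\{-\int_0^t\zeta(X_s)ds\Big\}, \tag{3.2}$$
and it hits every $y>x$.

The usual many-to-one formula now takes the following form. Let $S$ be a fixed time or a hitting time $H_y$ with $y>x$, and let $F\ge0$ be a functional of the path stopped at $S$. For the free system started at $x$,
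$$\mathbf E_\xi\sum_{\text{lines stopped at }S}F=Q_x\big[e^{\vartheta S-(K_{X_S}-K_x)}F\big]. \tag{3.3}$$

Under $Q$ the pieces of path between $H_x$ and $H_{x+1}$ are independent. We measure their size by
$$O_x:=H_{x+1}-H_x+\max_{H_x\le t\le H_{x+1}}|X_t-x|.$$
By (3.2) and (3.1),
$$Q_x(H_{x-r}<\infty)\le e^{-(K_x-K_{x-r})},\qquad \mathbf E\,Q_0(H_{-r}<\infty)\le e^{-cr}. \tag{3.4}$$
Under $Q_0$ the density (3.2) is at most $1$ before $H_1$, so $Q_0(H_1\wedge H_{-r}>t)\le Ce^{-ct/r^2}$. Taking $r=\lceil t^{1/3}\rceil$ yields
$$\mathbf E\,Q_0(O_0>t)\le Ce^{-ct^{1/3}}. \tag{3.5}$$

These bounds hold locally uniformly when $\vartheta$ is replaced by any $\theta\ge\xi_+$. We may therefore differentiate under the expectations, which gives the properties of $\kappa(\cdot)$ stated in Section 2.1 and
$$\kappa_x'=Q_x[H_{x+1}]=2\sum_{y\le x}\frac{h(y)^2}{h(x)h(x+1)},\qquad -\kappa_x''=\mathrm{Var}_{Q_x}(H_{x+1})>0. \tag{3.6}$$
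The sum is the mean passage time of a birth and death chain with reversible measure $h^2$.

For a function $g$ of $\xi$, let $g_x$ be its shift by $x$, and let $g^{(r)}:=\mathbf E[g\mid\xi(y),-r\le y\le0]$. Call $g$ *almost local* if, for every $q\ge1$,
$$\|g\|_q<\infty\qquad\text{and}\qquad\|g-g^{(r)}\|_q=O(r^{-q}).$$
This class is closed under sums, products and Lipschitz maps.

**Lemma 3.1.** *(1) The functions $\kappa_0$, $Q_0[H_1^j]$ and $Q_0[O_0^j]$, $j\ge1$, are almost local.*

*(2) If $g$ is almost local, then $\|\sum_{x=0}^{n-1}(g_x-\mathbf Eg)\|_q\le C_q\sqrt n$ for every $q$. These sums satisfy the invariance principle with variance $\sum_x\mathrm{Cov}(g_0,g_x)$.*

**Proof.** (1) Let $F$ be $1$, $H_1^j$ or $O_0^j$. By (3.2), $e^{-\kappa_0}Q_0[F;O_0\le r]$ depends only on $\xi$ in $[-r,0]$. By (3.5) and Jensen's inequality, $\|Q_0[F;O_0>r]\|_q=O(r^{-q})$. So $e^{-\kappa_0}Q_0[F]$ is almost local. The case $F=1$ and (3.1) show that $\kappa_0$ and $e^{\kappa_0}$ are almost local, and the claim follows.

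(2) We use Gordin's decomposition [12]. Assume $\mathbf Eg=0$ and let $\mathcal G_x:=\sigma(\xi(y),y\le x)$. For $y\ge1$ we have $\|\mathbf E[g_y|\mathcal G_0]\|_q\le\|g-g^{(y-1)}\|_q$. Hence $R_x:=\sum_{y>x}\mathbf E[g_y|\mathcal G_x]$ converges in every $L^q$. The variables $g_x+R_x-R_{x-1}$ are stationary ergodic martingale differences. Burkholder's inequality and the martingale invariance principle finish the proof. $\square$

By Markov's inequality, each almost local $g$ satisfies w.o.p.
$$\Big|\frac1{|I|}\sum_{x\in I}g_x-\mathbf Eg\Big|\le L^{-1/8}\quad\text{for all intervals }I\subset[-L^8,L^8]\text{ with }|I|\ge\sqrt L. \tag{3.7}$$
Let $\mathcal R_L$ be the event that (3.7) holds for $\kappa_0,\kappa_0',\kappa_0''$ and $Q_0[O_0^6]$.

**Remark 3.1.** At fixed $\theta$, each $\kappa_y$ is nonincreasing in $\xi$, so $\kappa_x'$ is nondecreasing in $\xi$ by (3.6). Thus $\mu_x$ is nondecreasing in $\xi$, and strictly increasing in $\xi(x)$. Harris' inequality gives $\sigma^2\ge\mathrm{Var}(\mu_0)>0$.

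Now let $\xi(0)\in\{1,2\}$. As $p_+\downarrow0$, monotone convergence gives $\kappa(2)\to\operatorname{arcosh}2>1.3$ and $2\kappa'(2)\to2/\sqrt3<1.2$, so (S) holds. As $p_+\uparrow1$, we have $\kappa(2)\to0$ while $\kappa'(2)\ge c$, so (W) holds.

## 4 Proof of Theorem 2.1: the first step

Given a slope $\varepsilon$ and a path starting from $x$ at time $0$, put
$$V_t:=\vartheta t-(K_{X_t}-K_x)-\varepsilon(X_t-x),\qquad U_y:=V_{H_y}.$$
For the free system started at $x$, define two quenched probabilities.

- $\overline p_x(\varepsilon,m)$ is the probability that some line reaches $x+m$ with $U_y\le0$ for all $x\le y\le x+m$.
- $\underline p_x(\varepsilon,m,A)$ is the probability that some line reaches $x+m$ with $V_t\le A$ for all $t\le H_{x+m}$.

The next two propositions are proved in Section 8.

**Proposition 4.1.** *For $\eta\in(0,1)$ there are $a\in(0,1)$ and integers $m=m(L)$ and $\ell=\ell(L)\le L^7$, with $m=o(\ell\psi(L))$, such that outside an event of probability $O(L^{-a}\psi(L))$,*
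$$\overline p_x\big((1-\eta)\psi(L),m\big)\le e^{-(1+a)L}\quad\text{for all }0\le x\le\ell .$$

**Proposition 4.2.** *For $\eta\in(0,1)$ there is $a\in(0,1)$ such that for every $b>0$, w.o.p.,*
$$\underline p_0\big((1+\eta)\psi(L),\,2L^5,\,bL\big)\ge e^{-(1-a)L}.$$

### 4.1 A priori bounds

We construct each regulated system inside the free one, by declaring a removed particle and its descendants dead. For (M3), each particle carries an independent Poisson process of unit intensity on $\mathbb R_+^2$. It is removed at a point $(t,s)$ of this process if $s\le(k-1)/(2N)$, where $k$ is the number of living particles at its site.

Let $L:=\lfloor\log N\rfloor$, and call the points with $s\le e^{-\sqrt L}$ *marks*. Call a removal *crowded* if at least $N':=\lfloor Ne^{-\sqrt L}\rfloor$ living particles remain at or to the right of the removed particle. In all three models,
$$\text{every removal is crowded or occurs at a mark.} \tag{4.1}$$

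Let $(\mathcal F_t)$ be the filtration of this construction. Put $\overline M_t:=\max_{s\le t}M_s$ and $\tau_n:=\inf\{t:M_t=n\}$. Let $J_t(r)$ count the jumps made by living particles, at times $s\le t$, from sites $\ge\overline M_{s-}-r$.

**Lemma 4.1.** *With constants independent of $N$ and $\xi$:*

*(1) $\mathbf E_\xi[e^{c(\tau_{n+m}-\tau_n)}\mid\mathcal F_{\tau_n}]\le e^{Cm}$. In particular, $\mathbf E_\xi[(\tau_{n+m}-\tau_n)^2\mid\mathcal F_{\tau_n}]\le Cm^2$, and $\limsup\tau_n/n\le C$ a.s.*

*(2) $\overline M_t-M_t=o(t)$ a.s.*

*(3) For $r\ge1$, $\limsup J_t(r)/t\le CNr$ a.s.*

**Proof.** A removal never lowers $M_t$.

(1) Let $G_t:=M_t+\frac14\mathbf 1\{\text{at least two living particles are at }M_t\}$.

If the rightmost particle is alone, its jumps change $G$ by at least $+1$ or $-1$, each at rate $1/2$. Its branching raises $G$ by $1/4$, and no other event lowers $G$. If it is not alone, $G$ rises by $3/4$ at rate at least $1$. It can then fall only by $1/4$, at rate at most $3/2$.

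So for small $\alpha,c>0$, the process $e^{ct-\alpha G_t}$ is a nonnegative local supermartingale. Since $G_{\tau_n}=n$ and $G\le n+m$ up to $\tau_{n+m}$, optional stopping gives (1).

(2) Choose a rightmost particle predictably at each time, and let $S_t$ be the sum of the jumps made by the chosen particles. Then $S$ is a simple random walk and $M-S$ is nondecreasing. Hence $\overline M_t-M_t\le2\max_{s\le t}|S_s|$.

(3) The intensity of $J(r)$ is the number of living particles in $[\overline M_t-r,\overline M_t]$, so it suffices to bound its time average. For (M1) and (M2) this number is at most $N(r+1)$.

For (M3) it is at most $eZ_t$, where $Z_t$ is the sum of $e^{-(\overline M_t-x)/r}$ over the positions $x$ of the living particles. These weights sum to at most $2r$ over all sites $x\le\overline M_t$. By the Cauchy–Schwarz inequality, the drift of $Z$ is thus at most $CZ-Z^2/(4Nr)$. Therefore
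$$(1+Z_t)\exp\Big\{\int_0^t\Big(\frac{Z_s}{4Nr}-C'\Big)ds\Big\}$$
is a nonnegative local supermartingale for a suitable $C'$. It is a.s. bounded, so $\limsup t^{-1}\int_0^tZ_s\,ds\le4C'Nr$. $\square$

For a block length $\ell$, write
$$\Delta_k:=\vartheta(\tau_{(k+1)\ell}-\tau_{k\ell})-(K_{(k+1)\ell}-K_{k\ell}).$$

### 4.2 Upper bound on the speed

Take $a,m,\ell$ from Proposition 4.1, and let $\varepsilon=(1-\eta)\psi(L)$. Call the block $(k\ell,(k+1)\ell]$ *good* if the conclusion of that proposition holds for $\xi$ shifted by $k\ell$. By the ergodic theorem, the other blocks have density $o(\psi(L))$.

Let $\mathcal J_k$ be the number of jumps of living particles into sites of this block during $(\tau_{k\ell},\tau_{(k+1)\ell}]$. Call such a jump, into a site $x$, *successful* if the free descendants of the jumping particle realize the event defining $\overline p_x(\varepsilon,m)$.

Suppose that no jump is successful. Follow the ancestral line of the first living particle to reach $(k+1)\ell$, starting from $x_0=k\ell+1$. As long as $x_i+m\le(k+1)\ell$, there is $x_{i+1}\in(x_i,x_i+m]$ with $U_{x_{i+1}}>U_{x_i}$. This sequence ends within distance $m$ of $(k+1)\ell$. Since $H_{x_0}>\tau_{k\ell}$ and $U$ decreases by at most $C$ per site, we get
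$$\Delta_k\ge\varepsilon\ell-Cm. \tag{4.2}$$

Let $R:=\lceil e^{(1+a/2)L}\rceil$. By Lemma 4.1, $\limsup n^{-1}\sum_{k<n}\mathcal J_k\le CN\ell^2$. So the blocks with $\mathcal J_k>R$ have upper density at most $e^{-aL/3}$.

For a good block, the branching property at the first $R$ jumps gives
$$\mathbf P_\xi\big(\mathcal J_k\le R\text{ and (4.2) fails}\mid\mathcal F_{\tau_{k\ell}}\big)\le Re^{-(1+a)L}\le e^{-aL/3}.$$
This event belongs to $\mathcal F_{\tau_{(k+1)\ell}}$. By the martingale law of large numbers, the good blocks on which it occurs have upper density at most $e^{-aL/3}$.

Thus (4.2) holds outside a set of blocks of upper density $o(\psi(L))$. Every block satisfies $\Delta_k\ge-C\ell$, and $K_n/n\to\kappa$. Hence, with a deterministic $o(1)$,
$$\liminf_{n\to\infty}\vartheta\tau_n/n\ge\kappa+(1-\eta-o(1))\psi(L)\quad\text{a.s.} \tag{4.3}$$

### 4.3 Lower bound on the speed

Now let $\varepsilon=(1+\eta)\psi(L)$ and $\ell=L^5$, and take $a$ from Proposition 4.2.

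**Lemma 4.2.** *W.o.p., $\underline p_0(\varepsilon,L^5,L^2)\ge1-3e^{-L}$.*

**Proof.** W.o.p., $\underline p_x(\varepsilon,2\ell,L)\ge e^{-(1-a)L}$ for all $|x|\le\ell$.

Let $t_0=2L/\xi_-$. Comparison with a Yule process shows that there are at least $e^L$ particles at time $t_0$, except with probability $e^{-L}$. By a first moment bound, no line makes more than $CL$ jumps by then, except with probability $e^{-L}$. On these events $V=O(L)$ along all lines up to time $t_0$.

Each particle at time $t_0$ then has a suitable continuation independently, with probability at least $e^{-(1-a)L}$. All of them fail with probability at most $\exp(-e^{aL})$. $\square$

Let $b\in(0,1)$ be a small constant, chosen below. Call block $0$ *good* if $\mathcal R_L$ and the bound of Lemma 4.2 hold, and
$$\underline p_x(\varepsilon,2\ell,bL)\ge e^{-(1-a)L}\quad\text{for all }|x|\le\ell .$$
This holds w.o.p. Goodness of block $k$ is defined by shifting. We claim that for a good block,
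$$\mathbf P_\xi\big(\Delta_k>\varepsilon\ell+L^2+\vartheta L\mid\mathcal F_{\tau_{k\ell}}\big)\le C\ell^2e^{-\sqrt L}. \tag{4.4}$$

Move the space-time origin to $(\tau_{k\ell},k\ell)$. Put $V(t,x):=\vartheta t-K_x-\varepsilon x$, which is decreasing in $x$. Define $t_*\le C\ell$ by $V(t_*,\ell)=L^2$. We must bound the probability that $\tau_\ell>t_*+L$.

Note that $V(t,x)\le L^2$ forces $x\ge-L^2/\varepsilon\ge-\ell$. Call a crowded removal at $(t,x)$ *relevant* if $V(t,x)\le L^2$. Call a time *rich* if at least $e^{(1-a/2)L}$ living particles then satisfy $V\le L^2-bL$.

*Fact 1. Let $S=0$, or let $S<\tau_\ell$ be a rich stopping time. Except with conditional probability $C\ell e^{-\sqrt L}$, either $\tau_\ell\le t_*$ or a relevant removal occurs in $(S,t_*]$.*

Indeed, except with probability $3e^{-L}$, some particle living at time $S$ has a free line of descent that reaches $\ell$ with $V\le L^2$ throughout. For $S=0$ this is Lemma 4.2. For a rich time it follows from the independence of the subtrees.

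Such a line arrives by time $t_*$. Choose one without looking at the marks. It carries a mark with probability at most $t_*e^{-\sqrt L}$. If it carries none, then by (4.1) it either arrives alive or suffers a relevant removal.

*Fact 2. Suppose a relevant removal occurs at a stopping time $S<\tau_\ell$. Then $S+bL$ is rich, except with conditional probability $e^{-L}$.*

Let $x$ be the site of the removal. Give distinct colours to $N'$ living particles in $[x,\infty)$. At a branching, the colour passes to one child. At a crowded removal, it passes to an uncoloured particle at the same site or further right. Such a particle exists, because at most $N'-1$ other particles are coloured. At any other removal the colour is lost.

The jumps and marks received by the colours have constant intensities and never coincide. They are therefore independent Poisson processes, which we continue independently after a loss. A colour that receives no mark is not lost, and its position is at least $x$ plus the sum of its jumps.

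Let $C_0:=2(\vartheta+1)/\kappa$. With probability at least $e^{-C_1bL}$, where $C_1$ does not depend on $b$, a colour receives no mark during $[S,S+bL]$ and its jumps sum to at least $C_0bL$. On $\mathcal R_L$ it then satisfies
$$V\le L^2+\vartheta bL-\tfrac12\kappa C_0bL=L^2-bL .$$
Choose $b$ with $C_1b\le a/4$. The number of such colours is binomial with mean at least $e^{(1-a/3)L}$, and Chernoff's bound gives Fact 2.

Now let $S_0=0$. Let $S_i'$ be the time of the first relevant removal after $S_{i-1}$, and let $S_i=S_i'+bL$. On $\{\tau_\ell>t_*+L\}$ we have $S_i'\le t_*$ as long as no exceptional event of Facts 1 and 2 has occurred. This is impossible for $i>t_*+1$, so a union bound gives (4.4).

By (4.4), Lemma 4.1 (1) and the Cauchy–Schwarz inequality, $\mathbf E_\xi[\Delta_k\mid\mathcal F_{\tau_{k\ell}}]$ is at most $\varepsilon\ell+2L^2$ for a good block. For any block it is at most $C\ell$. The ergodic theorem and the martingale law of large numbers give
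$$\limsup_{n\to\infty}\vartheta\tau_n/n\le\kappa+(1+\eta)\psi(L)+O(L^{-3})\quad\text{a.s.} \tag{4.5}$$

Since $\eta$ is arbitrary, (4.3), (4.5) and Lemma 4.1 (2) prove (2.1). Together with Lemma 7.1 (1), this reduces Theorem 2.1 (1) and (2) to Propositions 4.1 and 4.2.

## 5 Preparation 2: A weighted second moment bound

Fix a cell length $n$, a slope $\varepsilon\in(0,1]$, and numbers $0<b<w\le1$ and $r>0$. For a path starting at $jn$, write $H=H_{(j+1)n}$ and put
$$\underline q_j:=\inf_{|z|\le r}Q_{jn}\Big(-wL\le z+V_t\le bL\ \text{ and }\ X_t\ge(j-1)n\ \ \forall t\le H;\quad|z+V_H|\le r\Big). \tag{5.1}$$

**Lemma 5.1.** *For every $k\ge1$,*
$$\underline p_0(\varepsilon,kn,bL)\ge\frac{c}{kn+L}\exp\Big\{-wL-2\varepsilon n-\max_{1\le i\le k}\sum_{j<i}\big(-\log\underline q_j-\varepsilon n\big)\Big\}.$$

**Proof.** We may assume that all $\underline q_j$ are positive. Define a law $\nu$ on paths stopped at $H_{kn}$ as follows. Successively for $j<k$, run $Q_{jn}$ conditioned on the event in (5.1), with $z$ equal to the current value of $V$.

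Let $\mathcal D_t$ be the density process of $\nu$ with respect to $Q_0$, and put
$$\omega_t:=\mathcal D_t\,e^{-\vartheta t+K_{X_t}}=\mathcal D_t\,e^{-V_t-\varepsilon X_t}.$$
For $H_{(i-1)n}\le t\le H_{in}$ we have, $\nu$-a.s.,
$$\mathcal D_t\le\prod_{j<i}\underline q_j^{-1},\qquad V_t\ge-wL,\qquad X_t\ge(i-2)n .$$
Hence $\omega_t\le\Theta$, where $1/\Theta$ is the exponential in the statement. Also $H_{kn}\le C(kn+L)$, $\nu$-a.s.

Let $Z$ be the sum of $\omega_{H_{kn}}$ over the lines stopped at $H_{kn}$. By (3.3), $\mathbf E_\xi Z=1$. Similarly, given the path of a particle up to a time $t<H_{kn}$, its descendants contribute $\omega_t$ to $Z$ on average. Decomposing pairs of lines at their splitting time and using (3.3) again,
$$\mathbf E_\xi Z^2=\nu\Big[\omega_{H_{kn}}+2\int_0^{H_{kn}}\xi(X_t)\,\omega_t\,dt\Big]\le C(kn+L)\,\Theta .$$
Finally, $\underline p_0(\varepsilon,kn,bL)\ge\mathbf P_\xi(Z>0)\ge1/\mathbf E_\xi Z^2$. $\square$

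## 6 Preparation 3: Small deviations in case (W)

In this section $\mathbf E\mu_0=0$, and $\varepsilon$ is a fixed positive multiple of $L^{-2}$. We take $n=DL^2$ with $D$ a fixed integer, and $r=bL/2$ in (5.1). Put also
$$\overline q_j:=\sup_{z\in\mathbb R}Q_{jn}\big(z+U_y\in[-wL,0]\ \text{ for }jn\le y\le(j+1)n\big).$$

**Lemma 6.1.** *Fix $\eta\in(0,1)$. Fix $0<b<w\le1$ for (6.1), and any $w>0$ for (6.2). If $D$ is large enough, then w.o.p., for all $k\le L^4$,*
$$-\sum_{j<k}\log\underline q_j\le(1+\eta)\gamma_\sigma w^{-2}Dk+\sqrt L, \tag{6.1}$$
$$-\sum_{j<k}\log\overline q_j\ge(1-\eta)\gamma_\sigma w^{-2}Dk-\sqrt L. \tag{6.2}$$

**Proof.** *Step 1: separating the walk from the environment.* Let $B_j$ and $f_j$ be the piecewise linear functions on $[0,D]$ whose values at $i/L^2$ are, respectively,
$$\frac\vartheta L\sum_{x=jn}^{jn+i-1}(H_{x+1}-H_x-\kappa_x')\qquad\text{and}\qquad\frac1L\sum_{x=jn}^{jn+i-1}\mu_x^{(L)} .$$
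For $f$ with $f(0)=0$, let $\|f\|$ be $1$ plus its Hölder seminorm of order $1/3$.

The sequence $(f_j)$ is stationary and $1$-dependent. By Lemma 3.1, $f_0$ converges in law to $\sigma W$. By the same lemma and Kolmogorov's criterion, every moment of $\|f_0\|$ is bounded uniformly in $L$.

We work on the following event, which holds w.o.p.:

- $\mathcal R_L$ holds;
- $|\mu_x-\mu_x^{(L)}|\le L^{-2}$ for $0\le x\le L^8$;
- $\|f_j\|\le L^{1/10}$ for $j\le L^4$.

In cell $j$ we then have $U/L=B_j+f_j+O(1/L)$ at the grid points. With $Q$-probability $1-O(1/L)$, all the $O_x$ of the cell are at most $\sqrt L$. In that case the constraint on $X_t$ in (5.1) holds, and $|V_t-U_x|\le C\sqrt L$ on $[H_x,H_{x+1}]$.

On $\mathcal R_L$ the variances and sixth moments of the increments are controlled by (3.7). Donsker's theorem for triangular arrays therefore gives:

$(*)$ Over any interval of $i\ge L$ sites in $[0,L^8]$, the walk with increments $\vartheta(H_{x+1}-H_x-\kappa_x')$, rescaled by $i$ in time and $\sqrt i$ in space, is within Prokhorov distance $o(1)$ of $\sigma_*B$. The $o(1)$ is uniform in the interval and in $\xi\in\mathcal R_L$.

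*Step 2: a crude bound.* We claim that for large $L$,
$$-\log\underline q_j\le C\|f_j\|^6, \tag{6.3}$$
where $C$ may depend on $b$ and $D$.

Interpolating $f_j$ on a mesh of size about $c\|f_j\|^{-3}$ gives a function $g$ with $\sup|g-f_j|\le b/8$ and Lipschitz constant at most $C\|f_j\|^3$. For $|z|\le bL/2$, the function
$$\tilde g(s):=-g(s)-\frac{zs}{DL}$$
has Lipschitz constant at most $1/\rho$, where $\rho:=c\|f_j\|^{-3}$. We take $c$ small enough that $7\rho\le b/8$. The event in (5.1) holds if $\sup|B_j-\tilde g|\le b/8$ and all $O_x\le\sqrt L$.

Cut the cell into pieces of rescaled length between $\rho^2$ and $2\rho^2$. Each piece has at least $L$ sites, and $\tilde g$ varies by at most $2\rho$ on it. Suppose that $|B_j-\tilde g|\le\rho$ at the start of a piece. By $(*)$, with probability at least $c$, this difference stays below $7\rho$ on the piece and is at most $\rho$ at its end, while all the $O_x$ of the piece are at most $\sqrt L$. There are at most $D/\rho^2$ pieces, and (6.3) follows.

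*Step 3: comparison with Brownian motion.* For continuous $f$ with $f(0)=0$, put $Y^f:=\sigma_*B+f$ and
$$\underline\varphi(f):=\inf_{|z|\le b/2}\mathbb P\big(-w+\tfrac b4<z+Y^f_s<\tfrac{3b}4\ \ \forall s\le D,\ \ |z+Y^f_D|<\tfrac b4\big).$$
This function is positive and lower semicontinuous. It is therefore bounded below on each compact set $\{\|f\|\le A\}$.

By Step 1, $\underline q_j\ge\underline\varphi(f_j)-o(1)$ uniformly. Hence, for fixed $A$ and large $L$,
$$-\log\underline q_j\le\Phi(f_j),\qquad \Phi(f):=(1-\log\underline\varphi(f))\mathbf 1_{\{\|f\|\le A\}}+C\|f\|^6\mathbf 1_{\{\|f\|>A\}}.$$
The first term of $\Phi$ is bounded and upper semicontinuous. The second has mean at most $1$ when $A$ is large. Thus
$$\limsup_{L\to\infty}\mathbf E\,\Phi(f_0)\le2-\mathbb E\log\underline\varphi(\sigma W)\le(1+\eta)\gamma_\sigma w^{-2}D-2 .$$
The last inequality holds for large $D$ by Theorem I, applied to the tube $[-w+3b/8,\,5b/8]$ and the final window $[-b/8,b/8]$. We choose $D$ first and then $A$.

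For the other direction, let $\iota>0$ and put
$$\overline\varphi(f):=\sup_z\mathbb P\big(-w-\iota\le z+Y^f_s\le\iota\ \ \forall s\le D\big).$$
This function is upper semicontinuous, and $\overline q_j\le\overline\varphi(f_j)+o(1)$ uniformly. So for large $L$,
$$-\log\overline q_j\ge\Phi'(f_j),\qquad\Phi'(f):=-\log(\overline\varphi(f)+1/A).$$
The function $\Phi'$ is bounded and lower semicontinuous. Take $\iota$ small, then $D$ large, then $A$ large. Theorem I and monotone convergence give
$$\liminf_{L\to\infty}\mathbf E\,\Phi'(f_0)\ge(1-\eta)\gamma_\sigma w^{-2}D+2 .$$

*Step 4: summation.* The sequences $\Phi(f_j)$ and $\Phi'(f_j)$ are stationary and $1$-dependent, with all moments bounded uniformly in $L$. So w.o.p. the sum of the first $k$ terms is within $k$ of its mean for all $L^{1/4}\le k\le L^4$. Also w.o.p., its absolute value is at most $L^{1/3}$ for all $k<L^{1/4}$. This proves (6.1) and (6.2). $\square$

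## 7 Preparation 4: The principal eigenvalue

In this section $\zeta=\xi_+-\xi$. The eigenvalue $\lambda(I)$ is the minimum of
$$\mathcal E(\phi):=\tfrac12\|\nabla\phi\|_2^2+\sum_x\zeta(x)\phi(x)^2,\qquad\nabla\phi(x):=\phi(x+1)-\phi(x),$$
over functions $\phi$ supported in $I$ with $\|\phi\|_2=1$.

Part (1) of the next lemma is a classical Lifshitz-type estimate (compare [2]). Part (2) holds with no regularity assumption on the law of $\xi(0)$.

**Lemma 7.1.** *(1) $\delta(n)\to0$, and $\delta(n)(\log n)^2\to\frac{\pi^2}2(\log p_+)^2\in(0,+\infty]$.*

*(2) For $\eta\in(0,1)$ there is $a\in(0,1)$ such that for large $L$,*
$$\mathbf P\big(\lambda_{L^{1+a}}\le(1-\eta)\delta(L)\big)\le L^{-a},\qquad\mathbf P\big(\lambda_{L^{1-a}}>(1+\eta)\delta(L)\big)\le e^{-L^a}.$$
*In particular, $\delta$ is slowly varying.*

**Proof.** (1) Let $s>0$ satisfy $p_s:=\mathbf P(\zeta(0)\le s)<1$. The longest run of sites in $[1,n]$ with $\zeta\le s$ has length $r\sim\log n/|\log p_s|$ in probability. A sine function on this run gives
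$$\lambda_n\le s+(1+o(1))\frac{\pi^2}{2r^2}.$$
Hence $\delta(n)\to0$. If $p_+>0$, the same argument with $s=0$ gives the required upper bound.

For the lower bound let $\phi$ be a minimizer. Let $l$ agree with $\phi$ off the runs and be linear across each run. Then $\|l\|_2^2\le Cr\lambda_n/s$. The function $\phi-l$ vanishes off the runs, and $\|\nabla(\phi-l)\|_2^2\le\|\nabla\phi\|_2^2\le2\lambda_n$. The Dirichlet Poincaré inequality on each run gives
$$1\le\|\phi-l\|_2+\|l\|_2\le(1+o(1))\,\frac r\pi\sqrt{2\lambda_n}.$$
Now let $s\downarrow0$.

(2) Write $\delta=\delta(L)$, $R=\lceil\delta^{-3/4}\rceil$ and $F(t)=\mathbf P(\lambda_R\le t)$. By (1), $R=L^{o(1)}$, $R\delta\to0$ and $R^{-2}=o(\delta)$. For $n\ge R$,
$$\mathbf P(\lambda_n>t)\le e^{-\lfloor n/R\rfloor F(t)},\qquad\mathbf P(\lambda_n\le t)\le nF(t+CR^{-2}). \tag{7.1}$$
The first bound comes from disjoint subintervals.

For the second, take $\chi$ supported on $R$ consecutive sites, with $\|\chi\|_2=1$ and $\|\nabla\chi\|_2^2\le CR^{-2}$. Let $\chi_y$ be its translates. For normalized $\phi$,
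$$\sum_y\|\chi_y\phi\|_2^2=1,\qquad\sum_y\mathcal E(\chi_y\phi)\le\mathcal E(\phi)+CR^{-2}.$$
So some subinterval of $[1,n]$ with $R$ sites has eigenvalue at most $\lambda_n+CR^{-2}$.

Fix an integer $k\ge4$ such that $u:=1+5/k$ satisfies $u^3\le1+\eta$. We claim that for large $L$,
$$F(t)\le F(ut)^{k/(k-1)}\quad\text{for all }0<t\le2\delta. \tag{7.2}$$

Suppose $\lambda:=\lambda_R\le t$. Let $\phi\ge0$ be the normalized eigenfunction, extended by zero. Then $\mathcal A\phi\ge-\lambda\phi$ on $\mathbb Z$ and $\sum_x\mathcal A\phi(x)=0$, so $\|\mathcal A\phi\|_1\le2\lambda\sqrt R$. It follows that $(\nabla\phi)^2$ has total variation at most $C\lambda^2R=o(\lambda)$. The total variation of $\phi^2$ is at most $2\|\nabla\phi\|_2=o(1)$.

For a finitely supported sequence, the sum over a residue class modulo $k$ differs from $1/k$ of the full sum by at most the total variation. Delete all sites of one class $j$ and close the gaps. The squared norm of $\phi$ remains at least $1-1/k-o(1)$. Its energy increases by at most
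$$\frac12\sum_{x\equiv j}\big(\nabla\phi(x-1)^2+\nabla\phi(x)^2\big)\le\Big(\frac2k+o(1)\Big)\lambda .$$

Let $A_j$ be the event that the shortened potential $(\zeta(x):1\le x\le R,\ x\not\equiv j)$ has principal eigenvalue at most $ut$. Since $(1+2/k)/(1-1/k)<u$, we have shown that $\{\lambda_R\le t\}\subset\bigcap_jA_j$. By domain monotonicity, $\mathbf P(A_j)\le F(ut)$.

Each variable $\zeta(x)$ enters exactly $k-1$ of these $k$ events. Finner's generalized Hölder inequality [8] therefore gives
$$\mathbf P\Big(\bigcap_jA_j\Big)\le\prod_j\mathbf P(A_j)^{1/(k-1)},$$
which proves (7.2).

Because $\delta$ is a median, (7.1) gives $F(u\delta)\ge1/(2L)$ and $F(\delta/u)\le L^{-1+o(1)}$. By (7.2),
$$F(u^2\delta)\ge(2L)^{-1+1/k},\qquad F(\delta/u^2)\le L^{-1-1/(k-1)+o(1)}.$$
Using (7.1) once more proves (2) with $a=1/(3k)$. $\square$

## 8 Proof of Theorem 2.1: the second step

### 8.1 Case (W)

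**Proof of Proposition 4.1.** Let $\varepsilon=(1-\eta)\gamma_\sigma L^{-2}$, $m=L^4$ and $\ell=L^7$. Choose $w>1$ close to $1$, and apply (6.2) with a sufficiently small error parameter. By the Markov property, w.o.p., for all $y\le m$,
$$\pi_y:=Q_0\big(U_x\in[-wL,0]\ \text{ for }0\le x\le y\big)\le\exp\big\{-(1-\eta/2)\gamma_\sigma yL^{-2}+2\sqrt L\big\}.$$

Stop each line counted by $\overline p_0$ at the first $y$ with $U_y<-wL$, or at $m$ if there is none. The weight in (3.3) equals $e^{U_y+\varepsilon y}$. Hence
$$\overline p_0(\varepsilon,m)\le\sum_{y=1}^me^{-wL+\varepsilon y}\pi_{y-1}+e^{\varepsilon m}\pi_m\le e^{-wL+o(L)}.$$
Take $a=(w-1)/2$, and use a union bound over the starting points $0\le x\le\ell$. $\square$

**Proof of Proposition 4.2.** Let $\varepsilon=(1+\eta)\gamma_\sigma L^{-2}$. Choose $w<1$ with $(1+\eta/2)w^{-2}\le1+\eta$. By monotonicity we may assume $b<w$.

By (6.1) with $\eta/2$, w.o.p., $\sum_{j<i}(-\log\underline q_j-\varepsilon n)\le\sqrt L$ for all $i\le L^4$. Lemma 5.1 with $k=\lceil2L^5/n\rceil$ gives the lower bound $e^{-wL-o(L)}$. Take $a=(1-w)/2$. $\square$

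### 8.2 Case (S)

Write $\delta=\delta(L)$, and recall that $\mathbf E\kappa_0=\vartheta/v_0$ and $\mathbf E\kappa_0'=1/v_c$. Let $\mathcal H_I$ be the operator $-\mathcal A+\zeta$ on $I$ with zero boundary condition. By (3.2),
$$Q_y(X\text{ stays in }I\text{ up to time }s,\ X_s=z)=e^{-s\mathcal H_I}(y,z)\,\frac{h(z)}{h(y)}. \tag{8.1}$$

**Proof of Proposition 4.1.** Let $\varepsilon=(1-\eta)\beta\delta$ and $\alpha=(1-\eta/2)\delta$. Let $4a$ be the exponent that Lemma 7.1 (2) provides for $\eta/4$. Put
$$m=\lceil L^{1+2a}\rceil,\qquad\ell=\lceil L^{1+3a}\rceil,\qquad I=[-m,\ell+m].$$
Outside an event of probability $L^{-4a}$ we have $\lambda(I)\ge(1-\eta/4)\delta$. Since $\delta\ge c(\log L)^{-2}$, this probability and the ratio $m/\ell$ are small enough for the proposition.

Fix $0\le y<\ell+m$. Write $H=H_{y+1}$ and $G=\{H<H_{-m}\}$. By (8.1), the Cauchy–Schwarz inequality and (3.6),
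$$Q_y(H>s,\,G)\le e^{-s\lambda(I)}\Big(\sum_{z\le y}\frac{h(z)^2}{h(y)^2}\Big)^{1/2}\le C\sqrt{\kappa_y'}\;e^{-s\lambda(I)}.$$

Choose an integer $q$ whose conjugate exponent $q'$ satisfies $q'(1-\eta/2)<1-\eta/4$. Integrating the tail bound gives $Q_y[e^{q'\alpha H};G]\le C(1+\kappa_y')$. Next,
$$e^{\alpha H}\le1+\alpha H+\alpha^2H^2e^{\alpha H},\qquad H^2e^{\alpha H}\le H^{2q}+e^{q'\alpha H}.$$
Therefore
$$Q_y[e^{\alpha H};G]\le\exp\{\alpha\kappa_y'+C\alpha^2g_y\},\qquad g_y:=1+\kappa_y'+Q_y[H^{2q}].$$

The function $g_0$ is almost local, so we may assume (3.7) for it, as well as $\mathcal R_L$. Multiplying over $y$, we get, uniformly in $0\le x\le\ell$,
$$Q_x\big[e^{\alpha H_{x+m}};\,H_{x+m}<H_{-m}\big]\le e^{\alpha m(1/v_c+o(1))}.$$

Let $T=\vartheta H_{x+m}-(K_{x+m}-K_x)$. On $\{T\le\varepsilon m\}$ we have $e^T\le e^{\varepsilon m}\min(1,e^{\alpha T/\vartheta})$. So (3.3) and (3.4) yield
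$$\overline p_x(\varepsilon,m)\le Q_x[e^T;\,T\le\varepsilon m]\le e^{\varepsilon m}\big(e^{-\alpha m(\beta-o(1))}+e^{-cm}\big)\le e^{-c\delta m}\le e^{-2L}.\qquad\square$$

**Proof of Proposition 4.2.** Let $\varepsilon=(1+\eta)\beta\delta$. In (5.1) take
$$n=\lfloor L/\log L\rfloor,\qquad r=n/\log L,\qquad w=1/2,$$
and assume $b<w$. By Lemma 7.1 (2), w.o.p., $\mathcal R_L$ holds and every interval $I_j=(jn,(j+1)n)$ with $0\le j\le2L^5$ satisfies $\lambda(I_j)\le(1+\eta/2)\delta$.

We bound $\underline q_0$; the argument for the other cells is the same. By (3.7), Chebyshev's inequality and (3.4), the event
$$G:=\big\{|H_n-n/v_c|\le r/\vartheta,\ H_n<H_{-n}\big\}$$
has $Q_0$-probability at least $1/2$. Given $|z|\le r$, define a waiting time $s$ by
$$z+\vartheta(s+n/v_c)-K_n-\varepsilon n=0 .$$
Then $s=(\beta+o(1))n$.

Let $y$ be a point where the normalized nonnegative principal eigenfunction $\phi$ of $I_0$ is largest, so that $\phi(y)^2\ge1/n$. Require the walk to stay in $I_0$ during $[H_y,H_y+s]$ and to be at $y$ at time $H_y+s$. By (8.1) and the spectral expansion, this has probability at least $e^{-s\lambda(I_0)}/n$.

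Given this requirement, the path with the loop removed has law $Q_0$, by the Markov property. Require that path to lie in $G$. The full path then satisfies $|z+V_{H_n}|\le r$. It also satisfies $X_t>-n$ and $|z+V_t|\le Cn=o(L)$ for all $t\le H_n$. Since $\delta n\gg\log n$, for large $L$ we get
$$-\log\underline q_j\le(1+\eta/2+o(1))\beta\delta n+\log(2n)\le\varepsilon n .$$
Lemma 5.1 now gives the lower bound $e^{-L/2-o(L)}$. Take $a=1/4$. $\square$

This completes the proof of Theorem 2.1 (1) and (2).

## 9 Proofs of Theorem 2.1 (3), Corollary 2.1 and Theorem 2.2

**Proof of Theorem 2.1 (3).** Let $\mathcal C_n$ be the configuration of (M1) at time $\tau_n$, seen from $n$. Consider the event that the next $N-1$ transitions are branchings at $n$ and the following one is a jump to the right. Its conditional probability is at least some $q_N>0$, uniformly in $\xi$ and $\mathcal C_n$. On this event $\mathcal C_{n+1}$ equals a fixed configuration $\mathcal C_*$.

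We can therefore write
$$(\mathcal C_{n+1},\,\tau_{n+1}-\tau_n)=F\big(\mathcal C_n,\,\xi(n+\cdot),\,\Upsilon_n\big),$$
where $(\Upsilon_n)_{n\in\mathbb Z}$ are i.i.d. uniform variables independent of $\xi$, and $\mathcal C_{n+1}=\mathcal C_*$ whenever $\Upsilon_n\le q_N$.

Restarting the recursion at the most recent such index defines a stationary ergodic sequence. It coincides with the true sequence from some index on, and its time increments are integrable by Lemma 4.1 (1). So $\tau_n/n$ converges a.s. to a finite constant. This constant is positive, because the total jump rate is at most $N$. Lemma 4.1 (2) finishes the proof. $\square$

**Proof of Corollary 2.1.** We use the moment duality of Shiga and Uchiyama [22]. Apply Itô's formula to $\prod_x(1-u_t(x))^{k_x}$. The result is the generator of (M3) acting on $(k_x)$, with births at rate $\xi(x)k_x$ and deaths at rate $k_x(k_x-1)/(2N)$.

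Hence the quenched mean of $u_t(x)$ is the probability that (M3), started from one particle at $x$, has a particle in $(-\infty,0]$ at time $t$. The law of $\xi$ is invariant under shifts and reflection, so $\mathbf E\,u_t(x)=\mathbf P(M_t\ge x)$. The claim follows from Theorem 2.1 and $0\le u\le1$. $\square$

**Proof of Theorem 2.2.** Fix $\eta\in(0,1)$ and let $L_i=\lfloor(1+\eta)^i\rfloor$. We have $\varrho_\xi(\varepsilon)\le\overline p_0(\varepsilon,m)$. So Proposition 4.1 and the Borel–Cantelli lemma give, a.s. for large $i$,
$$\varrho_\xi\big((1-\eta)\psi(L_i)\big)<e^{-L_i}. \tag{9.1}$$
We next show that, a.s. for large $L$,
$$\varrho_\xi\big((1+\eta)\psi(L)\big)\ge e^{-L}. \tag{9.2}$$

Let $\varepsilon_L:=(1+\eta/2)\psi(L)$, and take $a$ from Proposition 4.2 for $\eta/2$. We apply that proposition, Lemma 4.2 and the Borel–Cantelli lemma. Almost surely, for every rational $b>0$, all large $L$ and all $0\le x\le L^6$,
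$$\underline p_x(\varepsilon_L,2L^5,bL)\ge e^{-(1-a)L},\qquad\underline p_x(\varepsilon_L,L^5,L^2)\ge1-3e^{-L}. \tag{9.3}$$
Also $c_\xi:=\inf_{y\ge1}K_y/y>0$ a.s.

Measure $U$ with the slope $(1+\eta)\psi(L)$. We build a line with $U_y\le0$ for all $y$ in stages. Each stage starts from the first particle to complete the previous one.

1. A fixed line makes $\lceil2bL/c_\xi\rceil$ consecutive jumps to the right, each within time $c_\xi/(2\vartheta)$. It keeps $U\le0$ and ends with $U\le-bL$. This has probability at least $e^{-C_\xi bL}$, and we choose $b$ with $C_\xi b<a/2$.
2. The first event in (9.3) carries the line $2L^5$ sites further with $U\le0$. It ends with $U\le-\eta\psi(L)L^5\le-L^2$.
3. For $n=L,L+1,\dots$, use the second event in (9.3) with $n$ in place of $L$. Stage $n$ starts at a site in $[0,n^6]$ with $U\le-n^2$. Since $\varepsilon_n\le\varepsilon_L$, it keeps $U\le0$ and ends with $U\le-\frac\eta2\psi(L)n^5\le-(n+1)^2$.

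All stages succeed with probability at least
$$e^{-aL/2}\,e^{-(1-a)L}\prod_{n\ge L}(1-3e^{-n})\ge e^{-L},$$
which proves (9.2).

Put $\Lambda:=-\log\varrho_\xi(\varepsilon)$. By (9.1) and (9.2), $\Lambda$ is finite and tends to infinity as $\varepsilon\downarrow0$. If $L_i<\Lambda\le L_{i+1}$, the monotonicity of $\varrho_\xi$ gives
$$(1-\eta)\psi(L_{i+1})<\varepsilon<(1+\eta)\psi(L_i).$$
Since $\psi$ is regularly varying, letting $\eta\downarrow0$ along a sequence yields $\psi(\Lambda)\sim\varepsilon$. The definition of $\psi$ and Lemma 7.1 (1) now give both parts of the theorem. $\square$
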